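\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hcap}{\mathrm{hcap}}

\title{Conformal loop ensembles: The Markovian characterization when loops may touch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sheffield and Werner proved that the conformal restriction axioms single out CLE$_\kappa$, $\kappa\in(8/3,4]$, among ensembles of disjoint simple loops. We allow the loops to touch each other and the boundary, and show that exactly one further family appears, the one associated with $\kappa\in(4,8)$. Thus the following two classes coincide:
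\begin{enumerate}
\item The non-trivial ensembles of simple loops with disjoint interiors that satisfy the conformal restriction axioms.
\item The ensembles of outer boundaries of outermost CLE$_\kappa$ loops, for $\kappa\in(8/3,8)$.
\end{enumerate}
We also show that a disjoint ensemble need not be assumed to consist of simple loops: any ensemble of disjoint filled continua with non-empty interiors that satisfies the axioms comes from a Brownian loop-soup. Both results follow from the fact that the axioms force the existence of a central charge.
\end{abstract}

\section{Introduction}

\subsection{Overview}

How much of a planar loop model is fixed by conformal invariance and the Markov property alone? For disjoint simple loops, Sheffield and Werner \cite{SW1,SW2} showed that only one parameter is left. Such an ensemble is a CLE$_\kappa$ with $\kappa\in(8/3,4]$, and it consists of the outer cluster boundaries of a Brownian loop-soup of intensity $c\le1$.

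Disjointness excludes the ensembles CLE$_\kappa$ with $\kappa\in(4,8)$, which describe critical percolation and the random-cluster models (see \cite{Sh}, and \cite{OA} for recent convergence results). Their loops touch each other and the boundary. The outer boundaries of these loops are still simple curves, and they satisfy the same axioms. To our knowledge the converse has remained open. Sheffield's characterization of the non-simple ensembles \cite[Section 5]{Sh} uses a stronger Markov property, formulated along a path that traces the loops. The restriction axiom only ever reveals entire loops, so it gives no direct access to Schramm's argument.

We prove this converse. The starting point is that a microscopic exploration and a macroscopic one can be performed in either order. Comparing the two orders shows that every ensemble satisfying the axioms responds to a deformation of the domain through the Brownian loop measure, with some coefficient $c\le1$. For disjoint ensembles this leads quickly to the loop-soup. For touching ensembles it identifies the law of each excursion of a loop from the boundary. We then use one loop as part of the boundary seen by another to determine how the excursions fit together.

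Several of these ideas have precedents. Commutation of explorations is due to Dub\'edat \cite{D2}, and infinitesimal forms of conformal restriction to Friedrich and Werner \cite{FW}. Cai and Gao \cite{CG} used an independent loop-soup to prove uniqueness of restriction measures for $c\in(0,1]$, and Section \ref{S.3} uses their device. Moments of Taylor coefficients were used for uniqueness by Chavez and Pickrell \cite{CP} and by Baverez and Jego \cite{BJ}. For negative $c$, see also Cai \cite{Cai}. In those uniqueness results the restriction formula is a hypothesis, whereas here it has to be derived.

\subsection{Notation and axioms}

\subsubsection{Set-up}

Let $\U$ be the unit disc and $\HH$ the upper half-plane. A \emph{cell} is a compact connected subset of $\overline\U$ with non-empty interior and connected complement in $\C$. A \emph{configuration} is a locally finite collection of cells, meaning that finitely many have diameter greater than $\eps$ for each $\eps>0$. We view it as a point measure on compact sets with the Hausdorff metric. We consider two kinds.
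\begin{itemize}
\item In a \emph{disjoint configuration}, the cells are pairwise disjoint and contained in $\U$.
\item In a \emph{loop configuration}, the cells are closed Jordan domains, different from $\overline\U$, with pairwise disjoint interiors. We call them \emph{loops} and identify them with their boundaries, oriented counterclockwise.
\end{itemize}
A compact connected subset of $\overline\U$ is \emph{anchored} if it meets $\partial\U$. If $A$ is anchored, $A^*$ denotes the union of $A$ and the cells that meet it. This set is anchored too, so the components of $\U\setminus A^*$ are simply connected. In other simply connected domains, boundaries and closures are understood in terms of prime ends, and loops are transported by mapping their interiors.

\subsubsection{Brownian loop-soups}

Let $L(A,B;D)$ be the mass of Brownian loops in $D$ that meet both $A$ and $B$, normalized as in \cite{SW2}. We omit $D$ when it is clear. Suppose that $B$ is a slit in $\HH$ with Loewner maps $(g_t)_{t\le T}$ and driving function $W$, and that $K$ is anchored and disjoint from $B$. Then \cite{LSW,LW}
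\begin{equation}\label{e.L}
L(K,B;\HH)=-\frac16\int_0^T Sh_t(W_t)\,dt,
\end{equation}
where $S$ is the Schwarzian derivative and $h_t$ maps the component of $\HH\setminus g_t(K)$ adjacent to $W_t$ conformally onto $\HH$.

We use the following results of \cite{SW2}. If $c>1$, the loop-soup of intensity $c$ has a single cluster. If $c\in(0,1]$, the closures of its clusters are disjoint, locally finite, and do not touch the boundary. The outer boundaries of the outermost ones then form a CLE$_\kappa$, where $\kappa\in(8/3,4]$ solves
$$c=c(\kappa):=\frac{(3\kappa-8)(6-\kappa)}{2\kappa}.$$
The function $c(\cdot)$ is a bijection from $(0,4]$ onto $(-\infty,1]$, and $c(\kappa)=c(16/\kappa)$.

\subsubsection{Conformal restriction axioms}

A random configuration $\Gamma$ satisfies the \emph{conformal restriction axioms} if the following hold.
\begin{enumerate}
\item Conformal invariance: Its law is preserved by the conformal automorphisms of $\U$. It therefore has a well-defined image $P_D$ in each simply connected domain $D\ne\C$.
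\item Restriction: For each anchored set $A$, given the cells that meet $A$, the other cells form independent samples of $P_V$ in the components $V$ of $\U\setminus A^*$.
\end{enumerate}
These are the axioms of \cite{SW1,SW2}, stated so as to accommodate cells that touch the boundary.

\subsection{Main results}

Fill each loop of a CLE$_\kappa$, that is, add to it the bounded components of its complement, and keep the maximal sets. We call the result the \emph{outer CLE$_\kappa$}. For $\kappa\le4$ it is the usual non-nested CLE$_\kappa$.

\begin{theorem}\label{t.touch}
A random loop configuration that is not almost surely empty satisfies the conformal restriction axioms if and only if it is an outer CLE$_\kappa$ for some $\kappa\in(8/3,8)$.
\end{theorem}

An anchored set cannot reach inside a filled loop without meeting the loop. This is why the statement concerns outer boundaries: the axioms do not constrain the way a non-simple loop is drawn inside its filling.

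\begin{theorem}\label{t.disjoint}
A random disjoint configuration satisfies the conformal restriction axioms if and only if it is distributed as the collection of filled outermost clusters of a Brownian loop-soup of some intensity $c\in[0,1]$. In particular, its cells are Jordan domains.
\end{theorem}

So each of the two geometric assumptions of \cite{SW1}, disjointness and simplicity, can be removed. We do not treat the case where both are removed at once.

The central charge is defined directly from the axioms in Proposition \ref{p.charge}, and the proofs show that it equals $c(\kappa)$ for the outer CLE$_\kappa$. This gives:

\begin{corollary}
The possible central charges of a non-empty loop configuration satisfying the axioms are the numbers in $(-2,1]$. There are exactly two such ensembles for each $c\in(0,1)$, and exactly one for each other value. The only one with $c=0$ is the outer CLE$_6$.
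\end{corollary}

Section \ref{S.2} constructs the central charge, and Section \ref{S.3} proves Theorem \ref{t.disjoint}. Section \ref{S.4} finds the intensity measure of the loops that touch the boundary, up to a constant factor. Section \ref{S.5} fixes that factor and completes the proof of Theorem \ref{t.touch}.

Apart from the loop-soup results above, we use standard facts about SLE$_\kappa(\rho)$ and Loewner chains, recalled in Section \ref{S.4}. Known properties of non-simple CLEs enter only in Section \ref{S.5}.

\section{The central charge of an ensemble}\label{S.2}

In this section $\Gamma$ is a random configuration of either kind that satisfies the axioms.

Let $\Ex_D$ be the Brownian excursion measure in $D$. It is conformally invariant, and the endpoints have density $H_D(a,b)$, where $H_\HH(a,b)=(a-b)^{-2}$. Restricting it to the excursions that stay in a subdomain gives the excursion measure of that subdomain, on the common part of the boundary. Sample $e$ from $\Ex_D$ and $\Gamma$ independently from $P_D$. We call the pair $(e,e^*)$ a \emph{probe} and write $\A_D$ for its distribution, which is an infinite measure.

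An \emph{object} $\omega$ is either a probe $(e,K)$ or a loop $K$ that meets the boundary. We use the uniform distance modulo reparametrization for curves, and the Hausdorff distance for the set $K$ of a probe. Let $m$ be a M\"obius invariant measure on objects that is finite on a neighbourhood of each object. Write $m_D$ for its conformal image in $D$, and for the sum over the components when $D$ is not connected. We say that $m$ \emph{commutes with probes} if, for objects $\omega$ and probes $\omega'=(e',K')$,
\begin{equation}\label{e.comm}
m_D(d\omega)\,\A_{D\setminus K}(d\omega')=\A_D(d\omega')\,m_{D\setminus K'}(d\omega)
\quad\text{on }\{K\cap K'=\emptyset\}.
\end{equation}
The measure $\A$ has this property. Indeed, by the restriction axiom, each side then describes $(e,e^*)$ and $(e',e'^*)$ for two independent excursions and a single configuration.

\begin{proposition}\label{p.charge}
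There is a number $c\le1$, depending only on the law of $\Gamma$, such that for every $m$ that commutes with probes and every anchored set $B$ in $D$,
\begin{equation}\label{e.ward}
m_{D\setminus B}(d\omega)=e^{cL(K,B;D)}\,m_D(d\omega)\quad\text{on }\{K\cap B=\emptyset\}.
\end{equation}
\end{proposition}

The proof is divided into four lemmas.

\begin{lemma}\label{l.point}
A fixed boundary point almost surely belongs to no cell.
\end{lemma}

\begin{proof}
Only loop configurations need an argument. In $\HH$, the probability that some loop contains $0$ and meets $\{|z|=r\}$ does not depend on $r$. Let $r\to0$ and $r\to\infty$ and use local finiteness. We find that almost surely, if a loop contains $0$, then a loop contains both $0$ and $\infty$. By invariance, on this event any two points of a fixed countable dense subset of the boundary lie on a common loop. Distinct loops cannot join interlaced pairs of points. Hence one loop contains the entire boundary, which we have excluded.
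\end{proof}

In particular, probes in $\HH$ are bounded. For a probe with endpoints $a,b$, let $\mathrm{cap}(K)$ be the logarithmic capacity of the union of $K$ and its mirror image. It is comparable to the diameter of $K$. Fix a smooth function $\chi\ge0$ with compact support in $\{(a,b,r):a\ne b,\ r>0\}$, and put
$$\psi(e,K)=\chi(a,b,\mathrm{cap}(K)),\qquad \psi_{x,\eps}(\omega)=\psi((\omega-x)/\eps).$$
We choose $\chi$ so that $\A_\HH(\psi)=1$, and set $u=\A_\HH(\psi\cdot\hcap(K))/2\in(0,\infty)$.

\begin{lemma}\label{l.probe}
There is $\alpha\in\R$ with the following property. Let $V\subset\HH$ be a simply connected domain that agrees with $\HH$ within distance $r$ of $x\in\R$, and let $h:V\to\HH$ be conformal. Then, as $\eps\to0$,
$$\A_V(\psi_{x,\eps})=1-\alpha\eps^2Sh(x)+o(\eps^2),\qquad
\A_V(\psi_{x,\eps}\cdot\hcap(K))=(2u+o(1))\eps^2,$$
uniformly in $V$ and $x$ for fixed $r$.
\end{lemma}

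\begin{proof}
Take $x=0$ and normalize $G=h^{-1}$ by $G(0)=0$, $G'(0)=1$, $G''(0)=0$. Put $s=-Sh(0)/6$. By reflection and Koebe's estimates, $s$ is bounded and
$$G_\eps(z):=G(\eps z)/\eps=z+s\eps^2z^3+O(\eps^3)$$
on bounded sets, uniformly in $V$. Conformal invariance gives $\A_V(\psi_{0,\eps})=\A_\HH(\psi\circ G_\eps)$. The integrand is supported on probes lying in a fixed ball whose endpoints are separated by a fixed distance. This set has finite mass.

For a non-polar compact set $F$ in that ball, the logarithm of the capacity of $G_\eps(F)$ is the maximum, over probability measures $p$ on $F$, of
$$\iint\log|z-w|\,dp\,dp+s\eps^2\,\mathrm{Re}\iint(z^2+zw+w^2)\,dp\,dp+O(\eps^3).$$
The maximizers converge weakly to the unique equilibrium measure of $F$. So the logarithm of the capacity changes by $O(\eps^2)$ uniformly in $F$. For fixed $F$, the change is $s\eps^2$ times a number depending only on $F$, plus $o(\eps^2)$. The same holds for the endpoints. Dominated convergence gives the first estimate. The second follows in the same way from $\hcap(G_\eps(K))\to\hcap(K)$.
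\end{proof}

\begin{lemma}
The identity \eqref{e.ward} holds with $c=6\alpha/u$.
\end{lemma}

\begin{proof}
It is enough to test it against a bounded continuous $f$ supported in a small neighbourhood of an object disjoint from $B$. We may take $D=\HH$, with this object bounded and contained in the closure of the unbounded component of $\HH\setminus B$, and with $B$ bounded.

Suppose first that $B$ is a slit, with the notation of \eqref{e.L}. Put $t_j=ju\eps^2$, $x_j=W_{t_j}$ and $n=\lfloor T/(u\eps^2)\rfloor$. Sample independent probes with sets $K'_0,\dots,K'_{n-1}$, according to the probability measures $\psi_{x_j,\eps}\A_\HH$. Let $\varphi_j$ be the hydrodynamically normalized map from the unbounded component of $\HH\setminus K'_j$ onto $\HH$. Set $\Phi_j=\varphi_{j-1}\circ\dots\circ\varphi_0$ and $D_n=\Phi_n^{-1}(\HH)$.

Fix $\theta>0$, and let $E$ be the event that $|\sum_{i<j}\hcap(K'_i)/2-t_j|\le\theta$ for all $j\le n$. Away from $x_j$,
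$$\varphi_j(z)=z+\frac{\hcap(K'_j)}{z-x_j}+O(\eps^3).$$
So on $E$ the maps $\Phi_j$ form an Euler scheme for Loewner's equation. On a neighbourhood of the objects in the support of $f$, the difference $\Phi_j-g_{t_j}$ tends to zero uniformly as $\eps\to0$ and then $\theta\to0$. In particular $\Phi_j(K)$ stays at a fixed distance from $x_j$. Applying \eqref{e.comm} $n$ times gives
$$\E\big[1_E\,m_{D_n}(f)\big]=\int m_\HH(d\omega)\,f(\omega)\,
\E^\omega\Big[1_E\prod_{j<n}\A_{\HH\setminus\Phi_j(K)}(\psi_{x_j,\eps})\Big].$$
Under $\E^\omega$, the $j$th probe has conditional law proportional to $\psi_{x_j,\eps}\A_{\HH\setminus\Phi_j(K)}$, and the sampling stops if the bound defining $E$ fails.

Under both laws, $\hcap(K'_j)/2$ is bounded by a constant times $\eps^2$ and has conditional mean $(u+o(1))\eps^2$. Thus $E$ has probability tending to one as $\eps\to0$. Now let $\theta\to0$. The left side tends to $m_{\HH\setminus B}(f)$, because $m_{D_n}(f)=m_\HH(f\circ\Phi_n^{-1})$. By Lemma \ref{l.probe} and \eqref{e.L}, the product is bounded and tends to
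$$\exp\Big(-\frac\alpha u\int_0^TSh_t(W_t)\,dt\Big)=e^{cL(K,B)}.$$
This proves \eqref{e.ward} for slits.

A crosscut is an increasing limit of slits. For general $B$, the unbounded component of $\HH\setminus B$ is an increasing limit of domains cut out by one crosscut. In both approximations the uniformizing maps converge near $K$, and $L$ converges monotonically. So \eqref{e.ward} passes to the limit.
\end{proof}

Apply \eqref{e.ward} to $m=\A$ in $\U$. For every measurable $F\ge0$ we get
\begin{equation}\label{e.mass}
\int\A_\U(de,dK)\,F(e)\,e^{cL(K,B)}1_{K\cap B=\emptyset}\ \le\ \int\Ex_\U(de)\,F(e)\,1_{e\cap B=\emptyset}.
\end{equation}
For disjoint configurations this is an equality, since the cells in a component of $\U\setminus B$ do not touch $B$.

\begin{lemma}\label{l.cone}
We have $c\le1$.
\end{lemma}

\begin{proof}
Suppose that $c>1$, and take an independent loop-soup of intensity $c$. Let $B_0$ be the intersection of $\overline\U$ with a small closed disc centred on $\partial\U$. Let $B_{n+1}$ be the union of $B_n$ and the Brownian loops that meet it. These sets are anchored.

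Fix an anchored $K$ disjoint from $B_0$, and define $B_n^K$ in the same way from the loops that avoid $K$. It is at positive distance from $K$. Given $B_n^K$, with probability $\exp(-cL(K,B_n^K))$ no loop meets both $K$ and $B_n^K$, and in that case $B_n=B_n^K$. Hence
$$1_{K\cap B_0=\emptyset}\le\E\big[e^{cL(K,B_n)}1_{K\cap B_n=\emptyset}\big].$$
Integrate against $F(e)\A_\U(de,dK)$, where $0<\Ex_\U(F)<\infty$. The left side is positive for small $B_0$, by Lemma \ref{l.point}. By \eqref{e.mass}, the right side is at most $\E\int\Ex_\U(de)F(e)1_{e\cap B_n=\emptyset}$. This tends to zero: the soup has a single cluster, and that cluster meets both $B_0$ and $e$.
\end{proof}

\section{Relation between disjoint ensembles and loop-soups}\label{S.3}

The ``if'' part of Theorem \ref{t.disjoint} is proved in \cite{SW2}. For the converse, let $\Gamma$ be a disjoint configuration satisfying the axioms. Since $L>0$, equality in \eqref{e.mass} forces $c\ge0$. Let $\Gamma^\circ$ be the collection of filled outermost clusters of a loop-soup of intensity $c$. It is empty if $c=0$.

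\begin{lemma}\label{l.cross}
For disjoint anchored sets $A$ and $B$, the event $\{A\cap B^*=\emptyset\}$ has the same probability for $\Gamma$ and $\Gamma^\circ$.
\end{lemma}

\begin{proof}
Let $B^\circ$ be the union of $B$ and the closed clusters of the soup that meet it. Fix an anchored $K$ disjoint from $B$, and define $B^K$ in the same way from the loops that avoid $K$. Because $c\le1$, the set $B^K$ is at positive distance from $K$. The event $\{K\cap B^\circ=\emptyset\}$ occurs exactly when no loop meets both $K$ and $B^K$, and then $B^\circ=B^K$. Therefore
$$1_{K\cap B=\emptyset}=\E\big[e^{cL(K,B^\circ)}1_{K\cap B^\circ=\emptyset}\big].$$
Integrate against $F(e)\A_\U(de,dK)$, and use the equality \eqref{e.mass} with $B^\circ$ in place of $B$. For $\Ex_\U$-almost every $e$, we obtain
$$P(e^*\cap B=\emptyset)=P(e\cap B^\circ=\emptyset).$$
This is the claim for $A=e$.

For general $A$, let $A^\delta$ be its closed $\delta$-neighbourhood. A set of excursions of positive measure stays in $A^\delta$ and separates $A$ from $B$. For such an excursion, and for either ensemble,
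$$\{A^\delta\cap B^*=\emptyset\}\subset\{e\cap B^*=\emptyset\}\subset\{A\cap B^*=\emptyset\}.$$
Since $B^*$ is compact, letting $\delta\to0$ finishes the proof.
\end{proof}

If $B$ is a slit, call the component of $\U\setminus B^*$ adjacent to $\partial\U\setminus B$ the \emph{outer component}. The events of Lemma \ref{l.cross} generate its $\sigma$-field. They are stable under intersection, because two sets $A$ can be joined by an arc of $\partial\U\setminus B$. So the outer component has the same law for both ensembles.

\begin{proof}[Proof of Theorem \ref{t.disjoint}]
Fix $\delta>0$ and put $O_0=\U$. Given $O_j$, choose measurably a largest open disc in $O_j$, of radius $r_j$, and a point where its boundary meets $\partial O_j$. Let $B_j$ be the segment of length $\min(\delta,r_j)$ from that point towards the centre. Let $O_{j+1}$ be the outer component for this slit in $O_j$, and let $R_j$ be the closure of $O_j\setminus O_{j+1}$. By restriction, $(R_j)$ has the same law for $\Gamma$ and $\Gamma^\circ$. It remains to recover the configuration from it as $\delta\to0$.

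First, $r_j\to0$. Otherwise the discs and segments converge along a subsequence, and a later disc contains the inner endpoint of an earlier segment. As cells have non-empty interior, each cell is removed at some step.

Next, $R_j$ contains $B_j^*$, computed in $O_j$, and is contained in its filling. Fix the configuration and $\rho>0$. For small $\delta$, each segment meets at most one cell of diameter greater than $\rho$. So $B_j^*$ lies within $\rho+\delta$ of that cell, or of $B_j$ if there is none. Since a cell has connected complement, the fillings of its neighbourhoods decrease to it. Letting $\delta\to0$ and then $\rho\to0$, we see that the sets $R_j$ of macroscopic diameter match the cells of macroscopic diameter one by one, with Hausdorff distances tending to zero. Hence $\Gamma$ and $\Gamma^\circ$ have the same law.
\end{proof}

\section{Loops that touch the boundary}\label{S.4}

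\subsection{Statement and comments}

Now let $\Gamma$ be a loop configuration satisfying the axioms in which, with positive probability, some loop touches $\partial\U$. We call such a loop a \emph{boundary loop}, and its points on $\partial\U$ its \emph{contacts}. Let $\mu$ be the intensity measure of boundary loops.

If a loop $\gamma$ has at least two contacts, its \emph{arcs} are the closures of the components of $\gamma\setminus\partial\U$. An arc $\eta$ from $a$ to $b$ has the interior of the loop on its left. The domain $P(\eta)$ on its right is its \emph{pocket}, bounded by $\eta$ and the counterclockwise boundary interval $(a,b)$. Let $M$ be the intensity measure of arcs.

From now on, $\kappa\in(0,4]$ is defined by $c(\kappa)=c$. Let $M_\kappa$ be the measure on curves whose endpoints $(a,b)$ have density $H_\U(a,b)$ and which, given the endpoints, are SLE$_\kappa(\kappa-2)$ from $a$ to $b$ with force point immediately to the left of $a$.

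\begin{proposition}\label{p.loop}
We have $\kappa\in(2,4)$, and $M=CM_\kappa$ for some $C\in(0,\infty)$. Every boundary loop has infinitely many contacts. Given an arc $\eta$ from $a$ to $b$, the rest of its loop is an SLE$_\kappa(\kappa-4)$ from $b$ to $a$ in the domain to the left of $\eta$, with force point immediately to the right of $b$. In particular, $\mu/C$ depends only on $\kappa$.
\end{proposition}

The law of one arc will follow from Proposition \ref{p.charge}. That proposition says nothing about the relation between different arcs of one loop. To get this relation we use the fact that a single arc, seen from the pocket of a neighbouring loop that touches it, breaks up into many arcs.

\subsection{Conditioning on one loop}

\begin{lemma}\label{l.palm}
(i) Almost surely, no two loops share a contact.

(ii) Under the measure $\E\sum_\gamma\delta_{(\gamma,\Gamma)}$, where the sum is over boundary loops, the other loops form, given $\gamma$, independent samples in the components of the complement of the cell $\gamma$.
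\end{lemma}

\begin{proof}
(i) Suppose that $\gamma$ and $\gamma'$ share a contact $x$. Some anchored polygonal path $A$, from a fixed countable family, meets $\gamma$ and avoids the cell $\gamma'$. Condition on the loops that meet $A$, and let $V$ be the component of $\U\setminus A^*$ containing the interior of $\gamma'$. The point $x$ is an endpoint of one of the countably many intervals of $\partial\U\setminus\gamma$. Also, $(A^*\cup\partial\U)\setminus\{x\}$ is connected, so there is only one accessible prime end of $V$ at $x$. Thus $\gamma'$ passes through one of countably many prescribed boundary points of $V$. By Lemma \ref{l.point}, this has probability zero.

(ii) It suffices to treat the loop $\gamma$ surrounding a fixed point, on the event that it is a boundary loop. Divide the circle into $2^n$ numbered closed intervals, and let $I_n$ be the first that meets $\gamma$. For each interval $I$, the event $\{I_n=I\}$ is determined by the loops that meet $I$, and so is $\gamma$ on this event. Given $\gamma$ and $I_n^*$, the components of $\U\setminus I_n^*$ therefore carry independent samples.

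By (i) and local finiteness, $I_n^*$ converges to the cell $\gamma$, which it contains. The component of any given point then converges in the Carath\'eodory sense. So its uniformized configuration converges, in the sense that the function
$$(z,w)\mapsto1\{z\text{ and }w\text{ are inside the same loop}\}$$
converges in $L^1(\U^2)$. This function determines the configuration, and the claim follows.
\end{proof}

The measure $\mu$ is locally finite, since at most one loop surrounds a given point. It also commutes with probes. By Lemma \ref{l.palm} and the restriction axiom, each side of \eqref{e.comm} is the intensity of triples $(\gamma,e,e^*)$ with $\gamma\cap e^*=\emptyset$. Hence \eqref{e.ward} holds for $m=\mu$.

\begin{lemma}\label{l.count}
For disjoint closed boundary intervals $J$ and $J'$, the number $N$ of loops meeting both has an exponential moment. Under $M$, the endpoints have density $CH_\U(a,b)$ with $0<C<\infty$.
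\end{lemma}

\begin{proof}
The probability $p$ that $N\ge1$ is a non-increasing function of the extremal distance between $J$ and $J'$. By Lemma \ref{l.point}, it tends to zero as $J$ shrinks to a point. After subdividing $J$, we may assume $p<1$.

The loops counted by $N$ are linearly ordered. Whether $\gamma$ is the $k$th depends only on $\gamma$ and the pocket on one side. A $(k+1)$st loop would lie in the pocket on the other side, where the extremal distance is at least as large. Lemma \ref{l.palm} gives $P(N\ge k+1)\le pP(N\ge k)$.

Each loop has at most one arc from $J$ to $J'$. So the endpoint measure is locally finite, and M\"obius invariance gives its form with $C\in[0,\infty)$.

Suppose that $C=0$. Then each boundary loop has a single contact. The loop surrounding $0$ meets $J$ with probability $q\,\mathrm{hm}_\U(0,J)$, where $q>0$ and $\mathrm{hm}$ is harmonic measure. Let $I$ be the closure of $\partial\U\setminus J$. By restriction, this probability also equals
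$$q\,\E\big[\mathrm{hm}_{\U\setminus I^*}(0,J)\,;\ 0\notin I^*\big].$$
That is strictly smaller, since $0\in I^*$ with positive probability.
\end{proof}

\subsection{The law of one arc}

We recall the SLE facts that we need, valid for all $\kappa\in(0,4]$ with $c=c(\kappa)$; see \cite{LSW,D1,D3,SchW,WW}. First, if $B$ is anchored and $x,y$ are boundary points of $D$ adjacent to the same component $D'$ of $D\setminus B$, the laws of chordal SLE$_\kappa$ from $x$ to $y$ satisfy
\begin{equation}\label{e.sle}
\Big(\frac{H_{D'}(x,y)}{H_D(x,y)}\Big)^{\frac{6-\kappa}{2\kappa}}\mathrm{SLE}_{D'}(d\beta)
=e^{cL(\beta,B;D)}1_{\beta\cap B=\emptyset}\,\mathrm{SLE}_D(d\beta).
\end{equation}

Next, for real $w<b$, let $\nu(\HH;\infty,w,b)$ be $(b-w)^{-4/\kappa}$ times the law of SLE$_\kappa(\kappa-2)$ from $w$ to $b$ with force point $\infty$. Define $\nu(D;o,w,b)$, for boundary points in counterclockwise order, by conformal covariance with weights $(\kappa-2)/2\kappa$, $(6-\kappa)/2\kappa$ and $1$ at $o$, $w$ and $b$. When $o$ is immediately to the left of $w$, the total mass is taken to be $H_D(w,b)$, as in $M_\kappa$. These measures have two properties.
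\begin{enumerate}
\item[(a)] If $B$ is anchored and meets $\partial D$ only in the interval $(w,b)$, then
$$\nu(D';o,w,b)(d\beta)=e^{cL(\beta,B;D)}1_{\beta\cap B=\emptyset}\,\nu(D;o,w,b)(d\beta),$$
where $D'$ is the component of $D\setminus B$ adjacent to $o$.
\item[(b)] In $(\HH;\infty,w,b)$, the measure is chordal SLE$_\kappa$ from $w$ to $\infty$ weighted by the local martingale $g_t'(b)(g_t(b)-W_t)^{-4/\kappa}$. Consequently, after a stopping time, the rest of the curve is described by $\nu$ in the slit domain, times a factor that does not depend on $b$.
\end{enumerate}

\begin{lemma}\label{l.arc}
We have $M=CM_\kappa$.
\end{lemma}

\begin{proof}
Work in $\HH$. Let $E$ be a compact subset of $\{-1<b<a<1\}$, and let $M_E$ be the finite measure on arcs with $(a,b)\in E$. Their pockets are unbounded. Let $\beta$ be a crosscut from $-1$ to $1$, and $D_\beta$ the domain under it. If a loop $\gamma$ has such an arc $\eta$, then $\gamma$ avoids $\beta$ exactly when $\eta$ does, and in that case $L(\gamma,\beta)=L(\eta,\beta)$. So \eqref{e.ward} and Lemma \ref{l.count} give
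\begin{equation}\label{e.arc}
\int M_E(d\eta)\,e^{cL(\eta,\beta)}1_{\eta\cap\beta=\emptyset}=C\iint_EH_{D_\beta}(a,b)\,da\,db.
\end{equation}
By (a), the measure $CM_\kappa$ satisfies the same identity. We show that this identity has only one solution.

Sample $\eta$ from the finite measure
$$\widetilde M(d\eta)=\Big(\frac{H_{P(\eta)}(-1,1)}{H_\HH(-1,1)}\Big)^{\frac{6-\kappa}{2\kappa}}M_E(d\eta),$$
and then an SLE$_\kappa$ curve $\beta$ from $-1$ to $1$ in $P(\eta)$. By \eqref{e.sle} and \eqref{e.arc}, the distribution of $\beta$ is determined by $\kappa$, $C$ and $E$.

For a crosscut $\eta$ with endpoints in $[-1,1]$, let $f_\eta$ map $\HH$ onto the unbounded component of $\HH\setminus\eta$, fixing $-1$, $1$ and $\infty$. Put $F_\eta(z)=1/f_\eta(1/z)$. By reflection, $F_\eta$ is a univalent self-map of $\C\setminus((-\infty,-1]\cup[1,\infty))$ with $F_\eta(0)=0$ and $F_\eta'(0)>0$. Its Taylor coefficients at $0$ are real, each is bounded uniformly in $\eta$, and together they determine $\eta$. By conformal invariance of SLE,
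$$F_\beta=F_\eta\circ\Psi,$$
where $\Psi$ is the map associated with an independent SLE$_\kappa$ in $\HH$.

Give the coefficient of $z^n$ weight $n$. A monomial of weight $k$ in the coefficients of $F_\eta\circ\Psi$ equals $\Psi'(0)^k$ times the same monomial for $F_\eta$, plus monomials of smaller weight whose coefficients are polynomials in those of $\Psi$. Since $\E[\Psi'(0)^k]>0$, induction on $k$ determines all moments of the coefficients of $F_\eta$ under $\widetilde M$. The variables are bounded, so $\widetilde M$ and $M_E$ are determined. M\"obius invariance finishes the proof.
\end{proof}

\subsection{The law of one loop}

Let $J$ be a closed boundary interval of $D$. If a loop has at least two contacts outside $J$, its \emph{run over $J$} is its portion from the last contact before $J$ to the first contact after $J$. Let $\mathcal R_{D,J}$ be the intensity measure of runs.

Suppose that $\xi$ is an initial portion of a run and ends at an interior point $w$. Let $D_\xi$ be the component of $D\setminus\xi$ in which the run continues, and let $o$ be the left side of its starting point. Put
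$$N^J_\xi=\int\nu(D_\xi;o,w,b)\,db,$$
where $b$ ranges over the interval of $\partial D$ from the end of $J$ to $o$. This measure is defined up to a constant factor.

\begin{lemma}\label{l.run}
Let $\tau$ be a stopping time for the run, and let $\xi$ and $\beta$ be the portions before and after $\tau$. On the event that $\tau$ falls strictly inside the last arc of the run, $\mathcal R_{D,J}$ has the form $Q(d\xi)N^J_\xi(d\beta)$ for some measure $Q$.
\end{lemma}

\begin{proof}
Consider pairs of distinct boundary loops $\gamma,\gamma'$ in $\U$, each with at least two contacts. Let $\eta$ be the arc of $\gamma$ whose pocket contains the interior of $\gamma'$, and define $\eta'$ symmetrically. In the domain $P(\eta')$, the curve $\eta$ is the run of $\gamma$ over the boundary interval $\eta'$. By Lemma \ref{l.palm} applied to $\gamma'$, the intensity of $(\eta',\eta)$ is
\begin{equation}\label{e.pair}
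M(d\eta')\,\mathcal R_{P(\eta'),\eta'}(d\eta).
\end{equation}

Now apply Lemma \ref{l.palm} to $\gamma$ instead. Split $\eta$ into $\xi$ and $\beta$ at the first time $\sigma$ that it hits a given closed rational disc, on the event that this happens at an interior point $w$. By Lemma \ref{l.arc} and (b), the measure $M$ takes the form
$$Q_0(d\xi)\int db\ \nu(\U\setminus\xi;o,w,b)(d\beta).$$
Given $\eta$, the loop $\gamma'$ has intensity $\mu_{P(\eta)}$. Restrict to the event that $\gamma'$ avoids $\beta$; it may touch $\xi$. By \eqref{e.ward} in the domain $\U\setminus\xi$, the joint measure is
$$Q_0(d\xi)\,\mu_{\U\setminus\xi}(d\gamma')\int db\ e^{cL(\gamma',\beta;\,\U\setminus\xi)}\,
1\{\gamma'\text{ is strictly to the right of }\beta\}\,\nu(\U\setminus\xi;o,w,b)(d\beta).$$
By (a), the last integral is a multiple of $N_\xi^{\eta'}(d\beta)$, computed in $P(\eta')$. The event that $\gamma'$ avoids $\beta$ says exactly that $\sigma$ is inside the last arc of the run. Comparing with \eqref{e.pair}, we get the claim in $(P(\eta'),\eta')$ for $M$-almost every $\eta'$, simultaneously for the countably many times $\sigma$.

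Fix one such $\eta'$. Since runs are simple, the times $\sigma$ are dense in each arc. For a general $\tau$, decompose according to the first $\sigma$ in an enumeration such that $\sigma\le\tau$ and the run has no contact during $[\sigma,\tau]$. This decomposition is known at time $\tau$, and (b) carries the factorization from $\sigma$ to $\tau$. The resulting statement is conformally invariant, so it holds for every $(D,J)$.
\end{proof}

Now condition on a marked arc $\eta$ from $a$ to $b$, and let $\zeta$ be the rest of its loop. Map the domain to the left of $\eta$ onto $\HH$, with $b\mapsto0$ and $a\mapsto\infty$. Then $\zeta$ is a simple curve from $0$ to $\infty$. It meets $\R$ in increasing order, along a subset of $[0,\infty)$ that has measure zero by Lemma \ref{l.point}. It therefore has a continuous driving function $W$, and its set of contact times has measure zero \cite[Proposition 6.12 and Lemma 2.5]{MS1}. Let $v_t$ be its last contact by time $t$, and put
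$$V_t=g_t(v_t+),\qquad X_t=V_t-W_t.$$

Apply Lemma \ref{l.run} to all intervals $J$ with rational endpoints that start in the boundary interval of $P(\eta)$ and end just after the current last contact. The factors of proportionality agree on overlaps. We obtain the following statement at any stopping time with $X_t>0$:
\begin{equation}\label{e.next}
\parbox{0.82\textwidth}{given the past, the law of the rest of the current arc, restricted to the event that it ends at a finite point, is a multiple of $\int_{V_t}^\infty\nu(\HH;\infty,W_t,y)\,dy$.}
\end{equation}
Here the arc is mapped by $g_t$. The total mass of this integral is infinite for $\kappa=4$, and is a constant times $X_t^{1-4/\kappa}$ for $\kappa<4$.

\begin{lemma}\label{l.perfect}
We have $\kappa<4$, and no boundary loop has an isolated contact.
\end{lemma}

\begin{proof}
We first treat loops with at least three contacts. Such a loop has, after any marked arc, an arc that ends at a finite point. If $\kappa=4$, the multiple in \eqref{e.next} must vanish, so there are no such loops.

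Let $\kappa<4$. If such a loop has an isolated contact, mark the arc ending there. Then $\zeta$ begins with an arc that ends in $(y,\infty)$ for some rational $y>0$. By \eqref{e.next}, the conditional probability at time $t$ that the current arc ends in $(y,\infty)$ is at most
$$\Big(\frac{X_t}{g_t(y)-W_t}\Big)^{4/\kappa-1},$$
which tends to zero as $t\to0$. So, whatever the value of $\kappa$, loops with at least three contacts have no isolated contact.

Suppose that loops with exactly two contacts occur, and let $\gamma$ be one. Since $C>0$, with positive probability a pocket of $\gamma$ contains a loop $\gamma'$ that touches both $\gamma$ and $\partial\U$. In the complement of $\gamma'$, the loop $\gamma$ has at least three contacts. Its two original contacts are isolated, by Lemma \ref{l.palm}(i). This contradicts Lemma \ref{l.palm}(ii) for $\gamma'$.

Thus every loop with more than one contact has a perfect set of contacts. Such loops exist because $C>0$, so $\kappa<4$. Finally, if $\gamma$ has a single contact, choose $\gamma'$ as before. It touches $\gamma$ at infinitely many points, and we reach the same contradiction.
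\end{proof}

\begin{proof}[Proof of Proposition \ref{p.loop}]
An arc of $\zeta$ ending at $\infty$ would make $a$ an isolated contact. So \eqref{e.next} describes the entire conditional law. Integrating the martingale in (b) over $y$ gives a constant times $X_t^{1-4/\kappa}$. Hence, away from the zeros of $X$, the curve evolves as SLE$_\kappa(\kappa-4)$ with force point $V$. In particular $X/\sqrt\kappa$ evolves there as a Bessel process of dimension $\delta=3-4/\kappa<2$.

We check that $V$ receives no additional push at the zeros of $X$. For $y>0$ not on $\zeta$, let $\ell_t(y)$ equal $g_t'(y)$ until $y$ is swallowed, and $0$ afterwards. It is non-increasing and absolutely continuous in $t$, because $g_t'(y)$ tends to zero when the arc over $y$ closes. As the contacts have measure zero, for $x>v_t$ we have
$$g_t(x)-V_t=\int_0^x\ell_t(y)\,dy.$$
By Fubini's theorem, $V$ is absolutely continuous. Thus $V_t=\int_0^t2\,ds/X_s$, and this integral is finite.

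The continuous non-negative process $Y=X^{2-\delta}$ is a local martingale away from its zeros. It is therefore a time-changed reflected Brownian motion. Since the zeros have measure zero, the time change is the one that defines the instantaneously reflected Bessel process. Moreover, $\int ds/X_s$ is a constant times
$$\int Y^{-(3-2\delta)/(2-\delta)}\,d\langle Y\rangle.$$
By the occupation formula, this is finite only if $\delta>1$, that is, $\kappa>2$. So $(W,V)$ is the driving pair of SLE$_\kappa(\kappa-4)$. It is locally bounded, so $\zeta$ cannot reach $\infty$ in finite time.

Finally, every boundary loop has exactly one arc whose pocket is adjacent to a fixed boundary point. Marking this arc expresses $\mu$ in terms of $CM_\kappa$ and the law of $\zeta$.
\end{proof}

\section{Identifying the ensemble}\label{S.5}

It remains to construct an ensemble for each $\kappa\in(2,4)$, and to show that there is no freedom in $C$.

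\begin{lemma}\label{l.exist}
For $\kappa'\in(4,8)$, the outer CLE$_{\kappa'}$ is a loop configuration satisfying the axioms. It has boundary loops, and its parameter in Proposition \ref{p.loop} is $\kappa=16/\kappa'$.
\end{lemma}

\begin{proof}
CLE$_{\kappa'}$ is a conformally invariant, locally finite collection of non-crossing loops, some of which touch the boundary \cite{Sh,MS3,MS4}. Given the loops that meet an anchored set $A$, the others form independent copies in the complementary components \cite[Section 3]{GMQ}.

In the whole-plane ensemble, the outer boundaries of the loops are simple SLE$_{16/\kappa'}$ loops \cite{ACSW}. By M\"obius invariance \cite{GMQ}, the complementary components of a whole-plane loop are Jordan domains, and they carry copies of CLE$_{\kappa'}$. So in $\U$ too, the outer boundaries are simple and have dimension $1+2/\kappa'$ \cite{Be}.

Restriction passes to the fillings. Since $A$ is anchored, it meets a filling only if it meets the loop. Consider a maximal filling that avoids $A$. Its interior avoids every filling that meets $A$, so it lies in one component $V$ of $\U\setminus A^*$. Filling this loop in $V$ or in the plane thus gives the same set.

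The arcs have dimension $1+\kappa/8$ by Lemma \ref{l.arc} and \cite{Be}, which identifies $\kappa$.
\end{proof}

\begin{proposition}\label{p.unique}
Two loop configurations that satisfy the axioms, have boundary loops and have the same parameter $\kappa$ are equal in law.
\end{proposition}

\begin{proof}
Call them $\Gamma_1$ and $\Gamma_2$. By Proposition \ref{p.loop}, we may assume that $\mu_1=t\mu_2$ with $t\in(0,1]$.

Apply Lemma \ref{l.palm}(ii) repeatedly. By induction on $k$, the $k$th factorial moment measure of the boundary loops of $\Gamma_1$ is $t^k$ times that of $\Gamma_2$. Each boundary loop meets two disjoint rational intervals, and the corresponding counts have exponential moments by Lemma \ref{l.count}. So these measures determine the law. We can therefore obtain the boundary loops of $\Gamma_1$ by keeping each boundary loop of $\Gamma_2$ independently with probability $t$.

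Let $I,J,J'$ be disjoint closed boundary intervals, and let $G$ be the closed interval between $J$ and $J'$ that avoids $I$. For $\Gamma_i$, let $V_i$ be the component of $\U\setminus I^*$ adjacent to the midpoint of $G$. Under our coupling, $V_2\subset V_1$.

Let $n(V)$ be the $(\mu_2)_V$-mass of loops that meet both $J$ and $J'$. It is zero unless the boundary of $V$ contains $G$ and parts of both intervals. Otherwise it is a positive non-increasing function of the extremal distance in $V$ between these parts. Thus $n(V_2)\le n(V_1)\le n(\U)<\infty$. The restriction axiom for $I$ gives
$$t\,\E[n(V_1)]=\mu_1(\gamma\text{ meets }J\text{ and }J'\text{ but not }I)=t\,\E[n(V_2)].$$

With positive probability, $\Gamma_2$ has a loop meeting both $I$ and $G$. There are finitely many such loops. If $t<1$, then with positive probability all of them are discarded, in which case $n(V_2)=0<n(V_1)$. This contradicts the last display. Hence $t=1$, and the boundary loops of the two ensembles have the same law.

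Now apply restriction with $A=\partial\U$. Reveal the boundary loops, then the boundary loops of each remaining component, and so on. The successive generations have the same joint law for both ensembles. As long as a fixed point lies in an unexplored component, it has a fixed positive probability of being surrounded by a loop of the next generation. Every loop surrounds a rational point, so every loop is revealed after finitely many generations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.touch}]
The outer CLE$_\kappa$ satisfies the axioms by \cite{SW2} for $\kappa\le4$ and by Lemma \ref{l.exist} for $\kappa>4$.

Conversely, let $\Gamma$ satisfy the axioms. If it has boundary loops with positive probability, then Proposition \ref{p.loop}, Lemma \ref{l.exist} and Proposition \ref{p.unique} show that it is an outer CLE$_{16/\kappa}$ with $\kappa\in(2,4)$.

Suppose that it has none. If two loops touched, some anchored polygonal path $A$ from a fixed countable family would meet the first and avoid the second. The second would then be a boundary loop of a component of $\U\setminus A^*$, which has probability zero. So $\Gamma$ is a disjoint configuration, and Theorem \ref{t.disjoint} shows that it is a CLE$_\kappa$ with $\kappa\in(8/3,4]$.
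\end{proof}

\end{document}
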